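\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\newtheorem{notn}[thm]{Notation}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\id}{\textup{id}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\bemb}{\overline{\textup{emb}}}
\newcommand{\imm}{\textup{imm}}
\newcommand{\map}{\textup{map}}
\newcommand{\Diff}{\textup{Diff}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\TOP}{\textup{TOP}}
\newcommand{\Wh}{\textup{Wh}}
\newcommand{\CE}{\textup{CE}}
\newcommand{\conf}{\textup{conf}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\sA}{\mathcal A}
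\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sY}{\mathcal Y}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{Concordance stability in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57N37, 57R40, 19D10}
\begin{abstract} The space of concordances of a compact smooth $d$-manifold maps to its stabilization, which is
described by algebraic $K$-theory. We show that this map is $(d-6)$-connected if $d$ is even and at least $8$.
No primes are inverted and there is no condition on the fundamental group. The estimate known so far, due to Igusa,
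is about $d/3$.
\end{abstract}
\maketitle

\section{Stability properties of concordance spaces}

\begin{defn} Let $M$ be a compact smooth manifold of dimension $d$, boundary and corners allowed. A \emph{concordance}
of $M$ is a diffeomorphism of $M\times I$ which is the identity near $M\times0\cup\partial M\times I$. The topological group
of these is $C(M)$. The \emph{stable concordance space} $\sC(M)$ is the homotopy colimit of the stabilization maps
$\sigma\co C(M\times I^k)\to C(M\times I^{k+1})$ of \cite{Hatcher,Igusa}.
\end{defn}

We call a space or spectrum \emph{$k$-connective} if it is $(k-1)$-connected. A map is \emph{$k$-connected} if its homotopy
fibers are $k$-connective. A map of spaces is \emph{homologically $k$-connected} if its relative integral homology vanishes in
degrees $\le k$. Fibers, colimits and orbits are always meant in the derived sense, and $\otimes$ is the smash product of spectra.

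\begin{expl} \label{expl-known} By \cite{Wald,WJR} we have $\sC(M)\simeq\Omega^{\infty+2}\Wh(M)$, where $\Wh(M)$ is the cofiber of the unit
map $\Sigma^\infty_+M\to A(M)$ to the algebraic $K$-theory of $M$. How much this says about $M$ itself depends on the connectivity of
$C(M)\to\sC(M)$. Igusa \cite{Igusa} proved that the map is $k$-connected if $d\ge\max\{2k+7,3k+4\}$.
As far as we know his slope $1/3$ has not been improved integrally, even for disks.

More is known after localization. Krannich \cite{Krannich} compared $BC(D^{2n})$ with the $K$-theory of the integers in
degrees up to about $2n$, at large primes. The rational stable range was determined by Krannich and
Randal-Williams \cite{KRW} for disks, and by Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LFME} for solid tori. In both cases it is $d$ minus
a small constant. So an estimate for $\sigma$ which is valid for all manifolds cannot have slope greater than $1$.
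\end{expl}

We obtain slope $1$, integrally, for all manifolds of even dimension. (The proof is in section~\ref{sec-stab}.)

\begin{thm} \label{thm-main} Let $M$ be a compact smooth manifold of even dimension $d\ge8$. Then the map $C(M)\to\sC(M)$ is
$(d-6)$-connected.
\end{thm}

\begin{cor} For such $M$ we have $\pi_jC(M)\cong\pi_{j+2}\Wh(M)$ if $0\le j\le d-7$. \qed
\end{cor}

\begin{cor} \label{cor-top} For even $d\ge8$ the canonical map
\[ \TOP(d+1)/\TOP(d)\lra\Omega^\infty\big(S^d\otimes A(*)\big) \]
is $(2d-4)$-connected.
\end{cor}
\proof The spaces $\TOP(k+1)/\TOP(k)$ form a spectrum equivalent to $A(*)$, see \cite{Wald,WJR}, and this explains the map.
The fiber of $S^d=\textup{O}(d+1)/\textup{O}(d)\to\TOP(d+1)/\TOP(d)$ is $d$-connected. Smoothing theory identifies its $d$-fold loop space
with $BC(D^d)$, compatibly with stabilization \cite{BL}. Therefore this fiber maps to the fiber of
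$QS^d\to\Omega^\infty(S^d\otimes A(*))$ by a $(2d-5)$-connected map. Since $S^d\to QS^d$ is $(2d-1)$-connected, the claim follows. \qed

\begin{rem} We do not prove the analog of theorem~\ref{thm-main} for odd $d$. In that case the theorem only says that one
stabilization is enough: $C(M\times I)\to\sC(M)$ is $(d-5)$-connected for $d\ge7$. In particular we do not claim that $\sigma$ is surjective on homotopy
groups in the new range when $d$ is even, only that it is split injective. What we lack is an analog of
proposition~\ref{prop-transfer} in the other parity.
\end{rem}

\begin{rem} Boavida de Brito and Weiss constructed finite presentations of truncated configuration categories \cite{BWpres} in order to prove
\cite{BWtorus} that maps of configuration categories model locally flat embeddings $\RR^\ell\to\RR^m$ when $m-\ell\ge3$ and $m\ge5$. In lower codimension
that statement fails \cite{KK}. Corollary~\ref{cor-top} gives information on the groups $\TOP(m)$ in codimension one.
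Configurations still do much of the work. We add many handles in the middle dimension, and then configurations of
cardinality $\le3$ are enough. The finiteness of unordered configuration spaces, which is also behind \cite{BWpres}, enters in lemma~\ref{lem-sections}.

The spaces of partitions used below are Waldhausen's \cite{Wald}. The idea of playing stable homology of moduli spaces against embedding calculus
goes back to Weiss; see \cite{Kupers}. It was applied to concordances, using the theorem of Botvinnik and Perlmutter \cite{BP},
in \cite{Krannich,KRW}, and these are the closest predecessors of our argument. We need the generalization of \cite{BP} in the preprint \cite{LF} of
Lobo Fernandes. Our own contribution is the integral calculation in theorem~\ref{thm-key}. The main results which we quote are
stated in appendix~\ref{sec-app}.
\end{rem}

The following reduction is due to Goodwillie, Krannich and Kupers \cite{GKK}.

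\begin{lem} \label{lem-reduce} It suffices to prove theorem~\ref{thm-main} for connected manifolds of the form $M'\times I$.
\end{lem}
\proof We may assume that $M$ is connected. Choose a handle decomposition, and let $M_0$ be the union of the handles of index $\le2$, pushed into the interior.
By general position, and since $\pi_1\textup{SO}(d-3)\to\pi_1\textup{SO}(d-2)$ is onto, $M_0$ has the form $M'\times I$.
The closure $U$ of $M\smallsetminus M_0$ has handles of index $\le d-3$ relative to $\partial M$. There is a fiber sequence
$C(M_0)\to C(M)\to\CE(U,M)$, compatible with stabilization. By theorem~\ref{thm-ce} its base is connected and the stabilization maps for the
base are at least $(d-2)$-connected. \qed

\section{Partitions and free modules} \label{sec-part}

From now on $d=2n$ with $n\ge4$, and $M=M'\times I$ is connected. Put $X=M\times[-1,1]$ and $N_0=M\times[-1,0]$.

\begin{defn} An \emph{immersed partition} is a compact $(2n+1)$-manifold $N$ with corners, together with an immersion $f\co N\to X$ which
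restricts to a diffeomorphism $f^{-1}(U)\to N_0\cap U$ for some neighborhood $U$ of $\partial X$. It is an \emph{embedded partition} if $f$ is
injective. We write $\partial_vN=f^{-1}(\partial X)$. The closure of the rest of $\partial N$ is the \emph{frontier} $F$.
\end{defn}

Partitions are multiplied by placing them side by side in the direction of the factor $I$ of $M$. (To make this associative we allow intervals
of variable length, as for Moore loops.) Let $N_1\subset X$ be $N_0$ with a \emph{standard $n$-handle} attached, that is, a thin neighborhood of a
round $n$-dimensional hemisphere which stands on $M\times0$ in some coordinate chart. Let $N_g$ be the $g$-th power of $N_1$.

\begin{notn} \label{not-spaces} All maps out of a partition $N$ are prescribed near $\partial_vN$, and they send nothing else to $\partial X$ or to $\partial_vN$.
There is no condition on $F$.
\begin{itemize}
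\item[(i)] $\emb^s(N,N)\subset\imm^s(N,N)\subset\map^s(N,N)$ are the monoids of embeddings, immersions and maps which are simple homotopy equivalences.
\item[(ii)] $\sP_g^\emb$ and $h\sP_g^\emb$ are the base point components of
\[ \emb(N_g,X)\hq\Diff(N_g)\quad\textup{and}\quad\emb(N_g,X)\hq\emb^s(N_g,N_g). \]
With $\imm(N_g,X)$ in place of $\emb(N_g,X)$ we get $\sP_g^\imm$ and $h\sP_g^\imm$. We omit the superscript in statements which apply to both.
\item[(iii)] $\sA_g$ is the base point component of $\map(N_g,X)\hq\map^s(N_g,N_g)$. As $\partial_vN\simeq M\simeq X$, it classifies retractive
spaces $N$ over $M$ which are simply equivalent to $M\vee\bigvee^gS^n$. The fiber $N_x$ over $x\in M$ is a based $n$-connective space.
\item[(iv)] Choose $x_0\in M$ and identify spectra parametrized by $M$ with modules over $R=\Sph[\Omega M]$. The family $\Sigma^{-n}\Sigma^\infty N_x$ is then a
free $R$-module $P$ of rank $g$. It is classified by a map from $\sA_g$ to $\sG_g=B\GL^s_g(R)$, where $\GL^s_g(R)$ consists of the
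components of $\GL_g(R)$ with zero Whitehead torsion.
\end{itemize}
\end{notn}

The inclusion $F\to N$ is $n$-connected. By the $s$-cobordism theorem every element of $\emb^s(N,N)$ is therefore isotopic to a diffeomorphism.
By isotopy extension, the fiber of $\sP_g\to h\sP_g$ through $N$ is $BC(F)$.

Taking the disjoint union over $g$ we obtain monoids and homomorphisms between them. The spaces $h\sP_0$, $\sA_0$ and $\sG_0$ are contractible, whereas
\[ \sH:=\sP_0^\emb\simeq BC(M). \]
Let $\sE_g$ be the orbit space for the left action of $\sH$ on $\sP_g$. There are maps
\begin{equation} \label{eqn-chain} \sP_g\lra\sE_g\lra h\sP_g\lra\sA_g\lra\sG_g \end{equation}
and a fiber sequence with simply connected base,
\begin{equation} \label{eqn-principal} \sP_g\lra\sE_g\lra B\sH. \end{equation}
Right multiplication by $N_1$ raises $g$ by one and respects both diagrams. A subscript $\infty$ indicates the colimit.
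Sections~\ref{sec-tensors} and~\ref{sec-points} are devoted to the next statement.

\begin{thm} \label{thm-key} The maps $\sE^\emb_\infty\to\sG_\infty$ and $\sE^\imm_\infty\to\sG_\infty$ are both homologically $(2n-4)$-connected.
\end{thm}

We need both variants. Embedded partitions can be stabilized with respect to dimension in a way which keeps the handles in the middle dimension.
Immersed partitions have known stable homology, as follows. Let $\tau\co\sP_g\to Q_0(M_+)$ be the Becker--Gottlieb transfer of the
universal bundle with fibers $N$, followed by $f$ and translated to the base point component.

\begin{prop} \label{prop-transfer} The maps $\tau$ induce an isomorphism from $H_*(\sP^\imm_\infty)$ to $H_*(Q_0(M_+))$.
\end{prop}
\proof Use theorem~\ref{thm-LF}, taking $B=X$ with its tangent bundle and $B^\partial=S(TX)$, the sphere bundle. A $\Theta$-structure on $N$ then amounts to a bundle map
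$TN\to TX$, and by Smale--Hirsch theory to an immersion $N\to X$. The map $F\to X$ is $n$-connected, $S(TX)\to X$ is $2n$-connected, and $N$ is obtained from $F$ by
attaching cells of dimension $n+1$. So the connectivity conditions hold. Right multiplication by $N_1$ is boundary connected sum with a framed $S^n\times D^{n+1}$.
The choice of framing is immaterial, because $\pi_n\textup{SO}(n+1)\to\pi_n\textup{SO}(2n+1)$ is onto. Hence $\sP^\imm_\infty$ is a component of the source in theorem~\ref{thm-LF}.

The spectrum $MT\Theta$ is the cofiber of $S(TX)^{-TX}\to X^{-TX}$, which is $\Sigma^\infty_+X$. In these terms the Pontryagin--Thom map is the collapse map followed by
a vector field which is normal along the boundary. Up to a translation and a self-equivalence of the target (reversing the normal direction), that is the definition of the transfer. \qed

\section{Unbalanced tensors} \label{sec-tensors}

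\begin{defn} Let $B=(B_0\to B_1\to\cdots)$ be a sequence of spaces. A \emph{system} $\FF$ on $B$ consists of a parametrized spectrum $\FF_g$ on each $B_g$ and
maps from $\FF_g$ to the pullback of $\FF_{g+1}$. Its \emph{homology} is the spectrum
\[ \HH(B;\FF)=\colim_g\,\colim_{B_g}\FF_g. \]
Systems of based spaces are defined in the same way. A system is \emph{built from} some given systems if it belongs to the smallest class which contains these and
is closed under colimits and extensions.
\end{defn}

Pullbacks of systems are suppressed in the notation. If $\FF$ is built from systems with $k$-connective homology, then it has $k$-connective homology.
For a map of sequences $p\co B'\to B$ let $\FF_p$ be the system on $B$ whose value at $b$ is the fiber of $\Sigma^\infty_+p^{-1}(b)\to\Sph$. There is a fiber sequence
\begin{equation} \label{eqn-serre} \HH(B;\FF_p\otimes\FF)\lra\HH(B';\FF)\lra\HH(B;\FF). \end{equation}
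In particular, if $p$ is $k$-connected and $\FF$ is $q$-connective, then the second arrow is $(k+q)$-connected.

\subsection{A vanishing statement}
Let $L$ and $L^\vee$ be the underlying spectra of $P$ and of $\textup{Hom}_R(P,R)$. The splitting of $P\oplus R$ makes both of them into systems on $\sG$. Put
\[ L^{a,b}=L^{\otimes a}\otimes(L^\vee)^{\otimes b}. \]
For discrete rings, results like the next one are due to Betley \cite{Betley} and Scorichenko \cite{FP}. The proof given here adapts a trick of Quillen \cite{Quillen}.

\begin{prop} \label{prop-vanish} If $a\ne b$, then $\HH(\sG;L^{a,b})\simeq0$.
\end{prop}
\proof Suppose $a>b$; in the other case interchange $L$ and $L^\vee$. Fix $r>0$. Let $\sM_g$ be the space of triples $(P,\alpha,v)$ where $P\in\sG_g$ and
\[ \alpha\in\big(\Omega^\infty\Sigma^r(L\otimes L^\vee)\big)^b,\qquad v\in\big(\Omega^\infty\Sigma^rL\big)^{a-b}. \]
Direct sum, with block sum for $\alpha$, makes $\sM=\coprod\sM_g$ into an $E_\infty$-monoid. Let $\varepsilon$ be the endomorphism which replaces $v$ by $0$.

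Choose an elementary automorphism of $\Sph\oplus\Sph$ which takes the vector $(1,1)$ to $(1,0)$. It induces a natural simple automorphism of
$P\oplus P=P\otimes(\Sph\oplus\Sph)$, which takes $(v,v)$ to $(v,0)$. This preserves $\alpha\oplus\alpha$, because $\alpha\oplus\alpha$ is the product of
$\alpha$ with the coevaluation of $\Sph\oplus\Sph$. So $\id\oplus\id$ and $\id\oplus\varepsilon$ are homotopic as maps $\sM\to\sM$.
After composing with the map $\gamma$ from $\sM$ to its group completion we can cancel, and we find $\gamma\simeq\gamma\varepsilon$.
By the group completion theorem, $\varepsilon$ induces the identity on $H_*(\sM_\infty)$.

The fiber of $\sM_g\to\sG_g$ is a product of $a$ based spaces. Its suspension spectrum contains the smash product $\FF$ of all the factors as a natural summand, and $\varepsilon$
annihilates that summand. It follows that $\HH(\sG;\FF)\simeq0$. The counit maps $\Sigma^\infty\Omega^\infty\to\id$ give an $(ra+r)$-connected
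map $\FF\to\Sigma^{ra}L^{a,b}$. Therefore $\HH(\sG;L^{a,b})$ is $r$-connective, and $r$ was arbitrary. \qed

\subsection{Odd systems}
\begin{defn} On a sequence of spaces which maps to $\sG$, let $\sO$ be the class of systems built from the $\Sigma^{n-2}L^{a,b}$ with $a+b$ odd and from
arbitrary $(2n-5)$-connective systems. A system $G$ of based spaces is \emph{odd} if it is $(n-2)$-connective and $\Sigma^\infty G\in\sO$.
\end{defn}

\begin{lem} \label{lem-odd} \textup{(i)} If two systems are related by a $(2n-5)$-connected map and one of them is in $\sO$, then so is the other. The same holds for oddness
of $(n-2)$-connective systems of based spaces.

\textup{(ii)} If $\FF\in\sO$, then $\Omega^\infty\FF$ is odd.

\textup{(iii)} If $G'\to G\to G''$ is a fiber sequence and $G',G''$ are odd, then $G$ is odd.

\textup{(iv)} If $Z$ is connected and $\Omega Z$ is odd, then $\Sigma^\infty Z\in\Sigma\sO$.
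\end{lem}
\proof For (i) use closure under cofibers and extensions. For (ii), note that $\FF$ is $(n-2)$-connective, so that $\Sigma^\infty\Omega^\infty\FF\to\FF$ is
$(2n-4)$-connected. By Ganea's theorem $G/G'\to G''$ is $(2n-4)$-connected and $\Sigma\Omega Z\to Z$ is $(2n-3)$-connected. This gives (iii) and (iv). \qed

\subsection{Section spectra}
The systems which we are going to meet assign to a partition $N$ a space of embeddings or of sections. The map from the value at $N$ to the
value at $N\cdot N_1$ is always the same one: embeddings and immersions are extended by the inclusion of $N_1$, and sections are extended by the base point.
This is possible because of the boundary conditions at $\partial_vN$. All comparison maps below commute with these extensions and are natural for diffeomorphisms.

Let $B_k\subset N^k$ consist of the tuples with some coordinate in $\partial_vN$, and let $A_k$ be the union of $B_k$ and the fat diagonal. For a $\Sigma_k$-equivariant
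parametrized spectrum $\EE$ on $N^k$ put
\[ \Gamma_k(\EE)=\Gamma(N^k,A_k;\EE)^{h\Sigma_k}, \]
where $\Gamma$ denotes the spectrum of sections which vanish on the second space. By excision this only depends on the restriction of $\EE$ to
the ordered configuration space $\conf_k(N)$. It is defined, as sections vanishing near $A_k$, even if $\EE$ is given only there.

\begin{lem} \label{lem-sections} Let $k\in\{2,3\}$. Suppose that $\EE$ is pulled back from a system of equivariant parametrized spectra on $M^k$, whose fiber
is built from $\Sigma^qL^{a,0}$. Then there is a fiber sequence of systems $\Gamma'\to\Gamma_k(\EE)\to\Gamma''$ where $\Gamma''$ is built from
$\Sigma^{q-kn}L^{a,k}$ and $\Gamma'$ is $(q-(k-1)n-1)$-connective. If $k=2$, then $\Gamma'$ is built from $\Sigma^{q-n-1}L^{a,1}$.
If $\EE$ is a system on $\sA$, then all this holds on $\sA$.
\end{lem}
\proof The spaces $A_k$ and $B_k$ are homotopy colimits of products of copies of $N$ and $M$. So everything is a homotopy functor of the retractive space $N$, and
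extension by the base point is pullback along $N\vee S^n\to N$. The pair $(N^k,A_k)$ is equivalent to a relative CW-space with finitely many cells, all of them free
and of dimension $\le kn$. Consequently the norm map identifies $\Gamma_k(\EE)$ with the homotopy \emph{orbits} of $\Gamma(N^k,A_k;\EE)$. Now take homotopy orbits in
\[ \Sigma^{-1}\Gamma(A_k,B_k;\EE)\lra\Gamma(N^k,A_k;\EE)\lra\Gamma(N^k,B_k;\EE). \]
The last term is $\Sigma^{-kn}(L^\vee)^{\otimes k}\otimes_{R^{\otimes k}}\EE$. The bar construction shows that it is built from $\Sigma^{q-kn}L^{a,k}$, since $R$ is connective.
The pair $(A_k,B_k)$ has relative dimension $\le(k-1)n$ up to homotopy. For $k=2$ it can be replaced by the diagonal pair $(N,\partial_vN)$, to which the bar construction
argument applies again. \qed

\medskip
Left multiplication by $N_0$ is homotopic to the identity. So we may assume that all our partitions $N$ contain a fixed copy of $N_0$ at the left end,
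and that $F$ contains a fixed copy of $M$ there. Then $N$ is obtained from $N_0$, and $F$ from $M$, by attaching collars and $n$-handles.

\begin{lem} \label{lem-window} Let $\EE'$ and $\EE$ be systems on $\sP$ of $q$-connective equivariant parametrized spectra on $\conf_k(N)$ and on $M^k$, respectively.
Suppose that their pullbacks to $\conf_k(N_0)$ are related by a $(q+w)$-connected map, where $w\le n-1$. Then $\Gamma_k(\EE')$ and $\Gamma_k(\EE)$ admit
$(q+w-kn)$-connected maps to a common third system. For $k=1$ the same is true with $F$ and $M$ in place of $N$ and $N_0$, for sections vanishing at the right end of $F$.
\end{lem}
\proof Truncate $\EE'$ and $\EE$ so that only the degrees $q,\dots,q+w-1$ remain. Mapping spaces between such spectra have no homotopy above degree $n-2$.
Therefore the $\infty$-category of families of them over a space depends only on the Postnikov $(n-1)$-type of that space. The maps
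\[ \conf_k(N_0)\lra\conf_k(N)\lra M^k \]
are equivalences on $(n-1)$-types, since the second map and the composition are $n$-connected. This remains true after taking homotopy orbits and forming total spaces over $\sP_g$, compatibly
for all $g$. So the given equivalence of the truncations extends from $\conf_k(N_0)$ to $\conf_k(N)$, as an equivalence of systems. The third system consists of the sections of this
common truncation. The argument for $F$ is identical. \qed

\section{Double points and triple points} \label{sec-points}

Here we go through the maps in~\eqref{eqn-chain}. With one exception their fibers have odd loop spaces. The exception comes from
the double points of an immersed partition.

\subsection{The two outer maps}
\begin{lem} \label{lem-wedge} The map $\sA\to\sG$ is $n$-connected, and the loop spaces of its fibers form an odd system on $\sA$.
\end{lem}
\proof On loop spaces the map is obtained from $\Gamma(N,M;N_x)\to\Gamma(N,M;QN_x)$ by restricting to some components. This map of section spaces is $(n-1)$-connected by the Freudenthal theorem.
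By theorem~\ref{thm-calc} its fiber over the identity has a natural $(2n-2)$-connected map to $\Omega^\infty$ of
\[ \Sigma^{-1}\Gamma\big(N,M;(\Sigma^nP\otimes\Sigma^nP)_{h\Sigma_2}\big)\simeq\Sigma^{-n-1}L^\vee\otimes_R(\Sigma^nL\otimes\Sigma^nL)_{h\Sigma_2}. \]
This is built from $\Sigma^{n-1}L^{2,1}$. \qed

\begin{lem} \label{lem-frontier} The fibers of $\sE\to h\sP$ are connected, and their loop spaces form an odd system on $\sP$.
\end{lem}
\proof Let $Z$ be the fiber through $N$. There is a natural fiber sequence $BC(M)\to BC(F)\to Z$, where the first arrow comes from the copy of $M$ at the left end of $F$.
So $Z$ is connected and $\Omega Z\simeq\CE(U,F)$, where $U$ is the closure of $F\smallsetminus M$. Relative to $\partial_0=U\cap\partial F$, the manifold $U$ has only $n$-handles.
Note that $\partial_0\to\partial_vN$ and $U\to F$ are homotopy equivalences.

By theorem~\ref{thm-ce}, $\CE(U,F)$ has a $(2n-5)$-connected map to the space of sections over $(U,\partial_0)$ of the fibration with fibers $\CE(x,F)$.
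These fibers are $(2n-2)$-connective. Replacing them by their suspension spectra alters the section space by a $(3n-5)$-connected map.
For $x\in M$ the map $\CE(x,M)\to\CE(x,F)$ is $(3n-5)$-connected, again by theorem~\ref{thm-ce}. We apply lemma~\ref{lem-window} with $q=2n-2$ and $w=n-3$. It remains to show that
$\Gamma(F,\partial_0;\EE)\in\sO$, where $\EE_x=\Sigma^\infty\CE(x,M)$ is a parametrized spectrum on $M$ which does not depend on $N$. There is a fiber sequence
\[ \Gamma(N,\partial_0;\EE)\lra\Gamma(F,\partial_0;\EE)\lra\Sigma\Gamma(N,F;\EE). \]
The first term is $\Sigma^{-n}L^\vee\otimes_R\EE$, which is built from $\Sigma^{n-2}L^{0,1}$. By Poincar\'e--Lefschetz duality, $\Gamma(N,F;\EE)$ is the homology of $(N,\partial_vN)$
with coefficients in $\EE\otimes S^{-TN}$, and extension by zero corresponds to the map induced by inclusion. Since $TN=f^*TX$, the last term is therefore
$\Sigma^{n+1}L\otimes_R(\EE\otimes S^{-TX})$. This is built from $\Sigma^{n-2}L^{1,0}$. \qed

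\subsection{The double point invariant}
We recall the obstruction to removing double points, in the spirit of \cite{Dax,KW}. For a $(2n+1)$-manifold $Y$ define a $\Sigma_2$-equivariant parametrized spectrum $z_Y$ on $Y\times Y$, with a section $\delta_Y$,
by the fiberwise cofiber sequence
\[ \Sigma^\infty_+\conf_2(Y)\lra\Sph\stackrel{\delta_Y}{\lra}z_Y. \]
By excision $z_Y\simeq\Delta_!S^{TY\otimes\epsilon}$, where $\epsilon$ is the sign representation and $\Delta_!$ is left Kan extension along the diagonal.
The fiber over $(x,y)$ is a Thom spectrum over the space of paths from $x$ to $y$, and it is $(2n+1)$-connective.

An immersion $\varphi\co N\to Y$ induces a map of Thom spectra $\varphi_*\co z_N\to(\varphi\times\varphi)^*z_Y$. Away from the double points of $\varphi$, the map $\varphi\times\varphi$ respects the decomposition into a
neighborhood of the diagonal and the configuration space. So there it identifies $\varphi_*\delta_N$ with $\varphi^*\delta_Y$. This applies in particular on $A_2$, and we obtain
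\[ e(\varphi):=\varphi_*\delta_N-\varphi^*\delta_Y\in\Omega^\infty T(\varphi),\qquad T(\varphi):=\Gamma_2\big((\varphi\times\varphi)^*z_Y\big). \]
If $\varphi$ is an embedding, then $e(\varphi)$ has a canonical nullhomotopy. For immersions $\varphi\co N\to N$ and $f\co N\to X$, the identification on $A_2$ which belongs to $f\varphi$ is the composition of
those for $\varphi$ and $f$. Adding and subtracting $f_*\varphi^*\delta_N$ therefore gives a natural equivalence
\begin{equation} \label{eqn-chainrule} e(f\varphi)\simeq f_*e(\varphi)+\varphi^*e(f). \end{equation}

For a partition $(N,f)$ we write $T=T(f)$. This is a system on $\sA$. By lemma~\ref{lem-sections} there is a fiber sequence
\begin{equation} \label{eqn-T} T'\lra T\lra T'',\qquad T'\textup{ built from }\Sigma^nL^{0,1},\quad T''\textup{ built from }\Sigma L^{0,2}. \end{equation}
In particular $T$ is $1$-connective. Let $\sY_g\to\sA_g$ be the fibration with fibers $\Omega^\infty T$. Because $e(f)$ is natural for self-embeddings of $N$, it defines a lift
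\[ e\co h\sP^\imm_g\lra\sY_g. \]
It is a map of sequences, since $N\cdot N_1$ has no double points other than those of $N$.

Now let $Y$ be $N$, or let $Y$ be $X$ in the case of embedded partitions. Let $\iota\co N\to Y$ be the inclusion, and let $\bemb(N,Y)$ be the fiber of
$\emb(N,Y)\to\imm(N,Y)$ over $\iota$. An element is a regular homotopy $(\varphi_t)$ from $\iota$ to an embedding. The loop $t\mapsto e(\varphi_t)$ defines a map
\[ D_Y\co\bemb(N,Y)\lra\Omega^{\infty+1}T(\iota). \]

\begin{lem} \label{lem-triple} The map $D_Y$ is $(n-1)$-connected. Its fiber $K_Y$ and the loop space $\Omega K_Y$ are odd systems on $\sP$.
\end{lem}
\proof We use theorem~\ref{thm-emb} and its notation. On $\conf_2(N)$ the section $\delta_N$ is canonically zero, and the base point of $\Phi_2$ gives an equivalence $z_Y\simeq\Sigma\Sigma^\infty\Phi_2$.
Up to sign, the value of $D_Y(\varphi_t)$ at $(x,y)$ is thus the loop $t\mapsto\delta_Y(\varphi_tx,\varphi_ty)$. This is the image under $\Phi_2\to Q\Phi_2$ of the point
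of $\Phi_2$ defined by the path $(\varphi_tx,\varphi_ty)$. In other words $D_Y$ is the composition
\[ \bemb(N,Y)\lra\Lambda_2\lra\Omega^\infty\Gamma_2(\Sigma^\infty\Phi_2). \]
The first arrow is $(n-1)$-connected, and its fiber has a $(2n-2)$-connected map to $\Lambda_3$. The second arrow is $(2n-1)$-connected because $\Phi_2$ is $2n$-connective.
So $K_Y$ agrees with $\Lambda_3$ up to $(2n-2)$-connected maps.

The value of $\Phi_3$ at $(x_1,x_2,x_3)$ is the total fiber, at $x_3$, of the pushout square formed by the complements in $Y$ of the subsets of $\{x_1,x_2\}$. The maps in that square are
$2n$-connected, so $\Phi_3$ is $(4n-1)$-connective by the Blakers--Massey theorem. Hence $\Lambda_3\to\Omega^\infty\Gamma_3(\Sigma^\infty\Phi_3)$ is $(5n-3)$-connected.
If the three points lie in $N_0$, then the $(n-1)$-connected inclusion $N_0\to Y$ extends the square to a strongly cocartesian $3$-cube. The higher Blakers--Massey theorem shows that
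$\Phi_3$ for $N_0$ maps to $\Phi_3$ for $Y$ by a $(5n-3)$-connected map.

The former does not depend on $N$. Its truncation below degree $5n-3$ descends to $M^3$, as in the proof of lemma~\ref{lem-window}.
We apply that lemma with $q=4n-1$ and $w=n-2$, and then lemma~\ref{lem-sections} with $a=0$. The outcome is that $\Gamma_3(\Sigma^\infty\Phi_3)$ agrees, up to
$(2n-3)$-connected maps, with a system built from $\Sigma^{n-1}L^{0,3}$. So it belongs to $\sO$, and so does its desuspension. Now use lemma~\ref{lem-odd}. \qed

\begin{lem} \label{lem-double} The fiber $W$ of $f_*\co T(\id_N)\to T$ is $n$-connective, and $\Omega^{\infty+1}W$ is an odd system on $\sP$.
\end{lem}
\proof We have $W=\Gamma_2(\EE')$, where $\EE'$ is the fiber of $z_N\to(f\times f)^*z_X$. Restrict to $N_0\times N_0\simeq M\times M$. The homotopy pullback of the diagonal of $N$
to $M\times M$ is the space of paths in $N$ with both ends in $M$. It fibers over the diagonal of $M$, with fibers $\Omega^\epsilon N_x$. (These are the loop spaces, with $\Sigma_2$ reversing loops.) Therefore
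\[ \EE'|_{M\times M}\simeq\Delta_!\big(S^{TX\otimes\epsilon}\otimes\Sigma^\infty\Omega^\epsilon N_x\big). \]
This is $3n$-connective. The evaluation map $\Sigma^\infty\Omega^\epsilon N_x\to S^{-\epsilon}\otimes\Sigma^\infty N_x$ is $(2n-2)$-connected. It gives a $(4n-1)$-connected map
to $\EE=\Delta_!(S^{TX\otimes\epsilon-\epsilon}\otimes\Sigma^nP)$, whose fiber over a point of $M\times M$ is built from $\Sigma^{3n}L^{1,0}$.
By lemma~\ref{lem-window} with $w=n-1$ and lemma~\ref{lem-sections}, $W$ agrees up to $(2n-1)$-connected maps with a system built from $\Sigma^nL^{1,2}$. \qed

\begin{prop} \label{prop-middle} The maps $e\co h\sP^\imm\to\sY$ and $h\sP^\emb\to\sA$ have connected fibers. The loop spaces of these fibers form odd systems on
$\sP^\imm$ and on $\sP^\emb$, respectively.
\end{prop}
\proof By Smale--Hirsch theory $\sA_g$ is also the base point component of $\imm(N_g,X)\hq\imm^s(N_g,N_g)$. By general position $\emb^s(N,N)\to\imm^s(N,N)$ is surjective on $\pi_0$.
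So the fiber of $h\sP^\imm\to\sA$ through $(N,f)$ is connected, with loop space $\bemb(N,N)$. The loop which belongs to $(\varphi_t)$ is the path of immersions $f\varphi_t$,
closed up by the self-embedding $\varphi_1$. Along this loop $T$ is trivialized by $\varphi_t^*$. By~\eqref{eqn-chainrule} the map induced by $e$ on the loop spaces of the fibers over $\sA$ is therefore
\[ f_*D_N\co\bemb(N,N)\lra\Omega^{\infty+1}T, \]
after translation by $e(f)$. It is $(n-1)$-connected by lemmas~\ref{lem-triple} and~\ref{lem-double}. As $\Omega^\infty T$ is connected, so is the fiber of $e$.
Its loop space $K$ is the fiber of $f_*D_N$. There is a fiber sequence $K_N\to K\to\Omega^{\infty+1}W$, and so $K$ is odd.

The fiber of $h\sP^\emb\to\sA$ is the base point component of $\bemb(N,X)\hq\bemb(N,N)$, provided that this orbit space is connected. The orbit map
$\bemb(N,N)\to\bemb(N,X)$ commutes with the $(n-1)$-connected maps $f_*D_N$ and $D_X$ to $\Omega^{\infty+1}T$. So the orbit space is indeed connected, and its loop space $G$ is the fiber
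of $K\to K_X$. The fiber sequence $\Omega K_X\to G\to K$ shows that $G$ is odd. \qed

\subsection{Homology of the base spaces and the proof of theorem~\ref{thm-key}}

\begin{prop} \label{prop-base} The maps $\sY_\infty\to\sA_\infty\to\sG_\infty$ are homologically $(2n-4)$-connected. If $a+b$ is odd, then $\HH(\sA;L^{a,b})$ and
$\HH(\sY;L^{a,b})$ are $n$-connective.
\end{prop}
\proof Let $p\co\sA\to\sG$ be the projection. It is $n$-connected, so proposition~\ref{prop-vanish} and~\eqref{eqn-serre} show that $\HH(\sA;L^{a,b})$ is $n$-connective for $a\ne b$.
Hence every system in $\Sigma\sO$ has $(2n-4)$-connective homology on $\sA$.

By lemma~\ref{lem-wedge} and lemma~\ref{lem-odd}(iv), the pullback of $\FF_p$ to $\sA$ is in $\Sigma\sO$. So is the pullback of $\FF_p\otimes L^{0,2k}$, for every $k\ge0$.
Since $\FF_p$ is $n$-connective, the map from the homology of $\FF_p\otimes L^{0,2k}$ on $\sA$ to its homology on $\sG$ is $2n$-connected. So the latter is $(2n-4)$-connective too, and by~\eqref{eqn-serre}
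\[ \HH(\sA;L^{0,2k})\lra\HH(\sG;L^{0,2k}) \]
is $(2n-4)$-connected. For $k=0$ this is the claim about $\sA_\infty\to\sG_\infty$. For $k>0$ the target vanishes, so the source is $(2n-4)$-connective.

For any system $\FF$ on $\sA$ we have
\[ \HH(\sY;\FF)\simeq\HH(\sA;\FF)\oplus\HH(\sA;\FF\otimes\Sigma^\infty\Omega^\infty T). \]
As $T$ is $1$-connective, theorem~\ref{thm-calc} shows that $\Sigma^\infty\Omega^\infty T$ is built from the $T^{\otimes k}$ with $k>0$ and from $2n$-connective systems.
By~\eqref{eqn-T} it is then built from
\[ L^{0,2k}\quad(k>0),\qquad\Sigma^nL^{0,2k-1}\quad(k>0),\qquad 2n\textup{-connective systems.} \]
All of these have $(2n-4)$-connective homology on $\sA$, which proves the claim about $\sY_\infty\to\sA_\infty$. After tensoring with $L^{a,b}$ where $a+b$ is odd, the systems of the first kind have $n$-connective
homology, and the others are $n$-connective themselves. This proves the last claim. \qed

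\begin{rem} It matters here that the fibers of $\sY\to\sA$ are the full spaces $\Omega^\infty T$. The individual homotopy groups of $T''$ contain $2$-torsion which
is linear in $L^\vee$. If we filtered by them, the parity argument would break down near degree $n$.
\end{rem}

\proof[Proof of theorem~\ref{thm-key}] Let $B=\sA$ in the embedded case and $B=\sY$ in the immersed case. By proposition~\ref{prop-base} it suffices to show that the two maps
\[ \sE\lra h\sP\lra B \]
are homologically $(2n-4)$-connected in the colimit. By lemma~\ref{lem-frontier} and proposition~\ref{prop-middle} both are $(n-1)$-connected.

For a bounded below system $\FF$ on $\sE$, the sequence~\eqref{eqn-principal} presents $\HH(\sE;\FF)$ as the colimit over $B\sH$ of a parametrized spectrum with fiber $\HH(\sP;\FF)$.
Since $B\sH$ is simply connected, $\HH(\sE;\FF)$ and $\HH(\sP;\FF)$ have the same connectivity.

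Let $a+b$ be odd. By proposition~\ref{prop-base} and~\eqref{eqn-serre}, $\HH(\sE;L^{a,b})$ is $(n-1)$-connective. Hence so is $\HH(\sP;L^{a,b})$. It follows that every system in $\Sigma\sO$ has
$(2n-4)$-connective homology on $\sP$.

Let $p$ be one of our two maps and let $B'$ be its target. The pullback of $\FF_p$ to $\sP$ is in $\Sigma\sO$, by lemma~\ref{lem-frontier}, proposition~\ref{prop-middle} and lemma~\ref{lem-odd}(iv).
So $\HH(\sP;\FF_p)$ and $\HH(\sE;\FF_p)$ are $(2n-4)$-connective. The system $\FF_p$ is $(n-1)$-connective and $\sE\to B'$ is $(n-1)$-connected, so that
$\HH(\sE;\FF_p)\to\HH(B';\FF_p)$ is $(2n-2)$-connected. Therefore $\HH(B';\FF_p)$ is $(2n-4)$-connective. By~\eqref{eqn-serre} with $\FF=\Sph$ this is what we had to show. \qed

\section{Two stabilizations} \label{sec-stab}

We recall Waldhausen's lower and upper stabilization of embedded partitions \cite{Wald}, in a form which suits us. Identify $(-1,1)$ with $\RR$. Write the partition as
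$N=\{u\le0\}$, where $u\co M\times\RR\to\RR$ has $0$ as a regular value and $u(x,t)=t$ outside a compact subset of the interior. For given $N$ these $u$ form a
convex set, so we can make $u$ part of the data. Put
\[ \sigma_\pm N=\big\{(x,y,t)\in M\times\RR\times\RR~\big|~u(x,t\mp y^2)\pm y^2\le0\big\}. \]
This agrees with $\{t\le0\}$ outside a compact set, and we view it as a partition for $M\times I$. Both operations respect the multiplication.
We use a prime for the spaces which belong to $M\times I^2$, with $n+1$ in place of $n$. There is an evident identification $\sG'=\sG$.

\begin{lem} \label{lem-stab} The operation $\sigma_-\sigma_+$ defines a homomorphism from $\coprod\sP^\emb_g$ to $\coprod(\sP^\emb_g)'$ with the following properties.
\begin{itemize}
\item[(i)] It commutes with the homomorphisms to $\coprod\sG_g$.
\item[(ii)] On homology, $\tau'\sigma_-\sigma_+$ agrees with $\tau$ followed by the inversion of $Q_0(M_+)$.
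\item[(iii)] For $g=0$ it agrees up to sign with $\sigma^2\co BC(M)\to BC(M\times I^2)$.
\end{itemize}
\end{lem}
\proof Use $t\mp y^2$ as the new vertical coordinate. Then $\sigma_+N=\{u+y^2\le0\}$ is a rounded form of $N\times I$. It projects to $N$ by a homotopy equivalence, and a standard $k$-handle
becomes a standard $k$-handle. The operation $\sigma_-$ is conjugate to $\sigma_+$ by the flip, which takes the closed complement and turns it upside down.
Over a manifold of dimension $m$ the flip converts a standard $k$-handle into a standard $(m-k)$-handle. So $\sigma_-$ raises the index by one, and $\sigma_-\sigma_+N_1$ is a standard $(n+1)$-handle.
We may take it as $N_1'$.

The partition $\sigma_-N=\{u\le y^2\}$ is the union of the parts where $y\ge0$ and where $y\le0$. Each of them projects to $X$ by a homotopy equivalence, and their intersection is $N$.
So $\sigma_-N$ is the fiberwise suspension of the retractive space $N$, naturally and multiplicatively. This gives (i). It also gives (ii), because the transfer
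is fiber homotopy invariant \cite{BG} and additive \cite{BS}.

For $g=0$, the map $\sigma_+$ is the usual stabilization of $h$-cobordisms, which deloops $\sigma$; see \cite{Wald,WJR}. The flip is the canonical involution, and it is well known that stabilization
anticommutes with it up to homotopy \cite{Hatcher,Vogell}. So $\sigma_-\simeq-\sigma_+$, which gives (iii). \qed

\medskip
\proof[Proof of theorem~\ref{thm-main}] By lemma~\ref{lem-reduce} we can assume that $M$ is as in section~\ref{sec-part}. By theorem~\ref{thm-key}, the map $\sE^\emb_\infty\to\sE^\imm_\infty$ is homologically
$(2n-5)$-connected. The fibrations $\sP_\infty\to\sE_\infty$ are both pulled back from the path fibration over the simply connected space $B\sH$. So
$\sP^\emb_\infty\to\sP^\imm_\infty$ is homologically $(2n-5)$-connected as well. By proposition~\ref{prop-transfer}, the same is true for $\tau$ on $\sP^\emb_\infty$.

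From here on all partitions are embedded. Lemma~\ref{lem-stab} gives a map of fiber sequences
\[
\begin{array}{ccccc}
\sP_\infty&\lra&\sE_\infty&\lra&B\sH\\
\downarrow&&\downarrow&&\downarrow\\
\sP'_\infty&\lra&\sE'_\infty&\lra&B\sH'.
\end{array}
\]
The results above apply also to the lower row, where all estimates are better by two. By part (ii) of the lemma, the left-hand arrow is homologically $(2n-5)$-connected. By part (i) and
theorem~\ref{thm-key}, the middle arrow is homologically $(2n-4)$-connected.

Let $\sE''$ be the pullback of $\sE'_\infty$ to $B\sH$. Then $\sE_\infty\to\sE''$ is homologically $(2n-5)$-connected, and consequently $\sE''\to\sE'_\infty$ is homologically $(2n-4)$-connected.
By the Serre spectral sequence, the lowest nonzero relative homology group of the latter map is that of $B\sH\to B\sH'$. These two spaces are simply connected, so the map between them
is $(2n-4)$-connected. Loop twice and use part (iii) of the lemma. We find that
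\[ \sigma^2\co C(M)\lra C(M\times I^2) \]
is $(d-6)$-connected. The same applies to $M\times I^2$, $M\times I^4$ and so on, with increasing estimates. Passage to the colimit finishes the proof. \qed

\appendix

\section{Results quoted from the literature} \label{sec-app}

The first statement is embedding calculus, in the case of $n$-handles in dimension $2n+1$. Let $N\subset Y$ be as in section~\ref{sec-points}. For $(x_1,\dots,x_k)\in\conf_k(N)$
let $\Phi_k$ be the total fiber, at the inclusion, of the cube $S\mapsto\emb(S,Y)$ where $S\subset\{x_1,\dots,x_k\}$. Let $\Lambda_k$ be the space of equivariant sections of the resulting fibration
which agree with the base section near $A_k$.

\begin{thm} \label{thm-emb} \cite{Weiss,GW,GK} There is a natural tower of spaces $T_k$ under $\emb(N,Y)$ such that $T_1\simeq\imm(N,Y)$, the map $\emb(N,Y)\to T_k$ is
$(k-1)(n-1)$-connected, and the fiber of $T_k\to T_{k-1}$ over the base point is $\Lambda_k$ for $k\ge2$. \qed
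\end{thm}

For a compact submanifold $U$ of a $d$-manifold $F$, a \emph{concordance embedding} is an embedding $U\times I\to F\times I$ such that the preimage of $F\times i$ is $U\times i$ for $i=0,1$, and which is
the inclusion near $U\times0\cup(U\cap\partial F)\times I$. The space of these is $\CE(U,F)$.

\begin{thm} \label{thm-ce} Suppose that $U$ has handles of index $\le p\le d-3$ relative to $U\cap\partial F$.
\begin{itemize}
\item[(i)] \cite{BLR} The space $\CE(U,F)$ is $(d-p-2)$-connective. If $V$ is disjoint from $U$ and has handles of index $\le q\le d-3$ relative to $V\cap\partial F$, then
$\CE(U,F\smallsetminus V)\to\CE(U,F)$ is $(2d-p-q-5)$-connected.
\item[(ii)] \cite{Goodwillie}, \cite[Thm.~2.3]{GW} If $U$ has codimension zero, then the natural map from $\CE(U,F)$ to its linear approximation in manifold calculus, the space of sections over $(U,U\cap\partial F)$ of the
fibration with fibers $\CE(x,F)$, is $(2d-2p-5)$-connected.
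\item[(iii)] \cite[Thm.~A]{GKK} The stabilization $\CE(U,F)\to\CE(U\times I,F\times I)$ is $(2d-p-5)$-connected. \qed
\end{itemize}
\end{thm}

\begin{thm} \label{thm-calc} \cite{Calc3,AK} \textup{(i)} An $n$-connective based space $K$, where $n\ge2$, has a natural $(3n-2)$-connected map to the fiber of a natural map
$QK\to Q((K\wedge K)_{h\Sigma_2})$, lifting the inclusion of $K$ in $QK$.

\textup{(ii)} For a $1$-connective spectrum $T$ there is a natural tower under $\Sigma^\infty\Omega^\infty T$ with layers $(T^{\otimes k})_{h\Sigma_k}$ for $k\ge1$. The map to the $k$-th stage is
$(k+1)$-connected. \qed
\end{thm}

Finally let $n\ge3$, and let $\Theta\co(B,B^\partial)\to(B\textup{O}(2n+1),B\textup{O}(2n))$ be a map of pairs, where $(B,B^\partial)$ is $1$-connected and $B^\partial$ is path connected. Let $\theta$ be the vector bundle on $B$
which it classifies, and let $MT\Theta$ be the cofiber of $(B^\partial)^{-\theta}\to B^{-\theta}$. Consider the moduli space of compact $(2n+1)$-dimensional $\Theta$-triads $(N,F,\partial_vN)$
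in which $\partial_vN$ is a fixed $\Theta$-manifold with nonempty boundary, $F\to B^\partial$ is $n$-connected and $N\cup_FB^\partial\to B$ is $(n+1)$-connected. Assume that it is not empty.

\begin{thm} \label{thm-LF} \cite[Thm.~B]{LF} After passing to the colimit under boundary connected sum with $S^n\times D^{n+1}$, the Pontryagin--Thom map from this moduli space to
$\Omega^\infty MT\Theta$ is acyclic. \qed
\end{thm}

When $M$ is a disk, the case which we use is already in \cite{BP}.

\end{document}
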